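\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\def\eps{\varepsilon}
\def\g{{\Gamma}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\exc}{exc}

\title{A combination theorem without the quasiisometrically embedded condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a tree of $\delta$-hyperbolic spaces with properly embedded
edge spaces is hyperbolic if and only if its hallways flare. The edge
spaces may be distorted on both sides. As an application, we characterize
by translation lengths the finite graphs of hyperbolic groups, with
arbitrary finitely generated edge groups, whose fundamental group is
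hyperbolic. We prove the corresponding theorem for relatively hyperbolic
groups.
\end{abstract}

\section{Introduction}

Bestvina and Feighn \cite{BF} proved that a tree of hyperbolic spaces is
hyperbolic if its hallways flare, provided that every edge space is
quasiisometrically (qi) embedded in both adjacent vertex spaces. Under this
proviso flaring is also necessary \cite{Ger}, and a weaker form of it
already suffices \cite{KS}. The proviso itself is not necessary.
Alibegovi\'c \cite{Ali} showed that a qi-embedding on one side is enough,
if the sides are chosen consistently and the edge spaces satisfy a compact
intersection condition there. Distortion on both sides occurs too: some of
Mosher's hyperbolic surface-by-free groups \cite{Mos} are amalgams of two
fibered $3$-manifold groups along the fiber. Halder \cite{Hal} treats
distorted edge spaces that come from metric bundles.

In Section \ref{2} we remove the qi-embedded condition altogether. Theorem
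\ref{combination} gives a necessary and sufficient condition for
hyperbolicity, assuming only that the edge spaces are properly embedded,
which is automatic for groups. The edge spaces are not even assumed to be
hyperbolic. The theorems of \cite{BF} and \cite{Ali} are special cases, and
neither is used in the proof.

In Section \ref{3} we turn to groups. Let $G$ be the fundamental group of a
finite graph of hyperbolic groups with f.g.\ edge groups. We prove that $G$
is hyperbolic if and only if there is a $K$ such that
\[\sum_{e\subset[u,v]}\|g\|_e\le K\,(\|g\|_u+\|g\|_v)\]
whenever $g$ fixes a segment $[u,v]$ of the Bass--Serre tree. Here
$\|\cdot\|$ is the stable word length in the indicated stabilizer. This is
a case of Theorem \ref{rh}, which characterizes relative hyperbolicity.
Sufficient conditions for relative hyperbolicity were given in
\cite{Ali,Dah,Osi,BW}. The closest earlier results are those of Mj and
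Reeves \cite{MR} and of Gautero \cite{Gau}, with converses in
\cite{MR,GH}. They assume that the edge groups are relatively hyperbolic
and qi-embedded on both sides. We assume neither.

Walls, good disks and surgery are taken from \cite{BF} and \cite{Ali}. The
idea of collapsing parabolic trees is from \cite{MR} and \cite{BW}. The new
ingredients are a resolution of polygons whose sides need not be
quasigeodesics, and a choice of scale that cuts almost all of a disk into
few thin hallways.

\section{A combination theorem}\label{2}

Graphs are simplicial, with edges of length 1. A {\it circuit} is a closed
edge path and a {\it cycle} is an embedded circuit. A connected graph is
$\delta$-hyperbolic if its Gromov products satisfy
$(x\cdot z)_o\ge\min\{(x\cdot y)_o,(y\cdot z)_o\}-\delta$. A simply
connected 2-complex with cells of bounded perimeter is {\it negatively
curved} if, for some $A$, each circuit of length $\ell$ bounds a van Kampen
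diagram with at most $A\ell$ cells. Its 1-skeleton is then hyperbolic.
Conversely, for each $\delta$ there are $P$ and $A$ such that a
$\delta$-hyperbolic graph becomes negatively curved, with constant $A$,
when a 2-cell is attached along every cycle of length at most $P$; see
\cite[III.H.2]{BH}.

A {\it tree of hyperbolic spaces} consists of a tree $T$, a
$\delta$-hyperbolic graph $X_v$ for each vertex $v$, and, for each edge
$e=[u,v]$, a connected graph $X_e$ that is identified with a subgraph of
$X_u$ and with a subgraph of $X_v$. (Lipschitz attaching maps are put in
this form by taking mapping cylinders.) We write $d_v$ and $d_e$ for the
intrinsic metrics. Attach 2-cells to each $X_v$ as above and glue in the
products $X_e\times[0,1]$. The result is a simply connected 2-complex $X$.
Its edges $\{x\}\times[0,1]$ are called {\it horizontal}. The constants
$\delta$, $P$ and $A$ are fixed from now on.

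Two edges of a graph are {\it $\rho$-close} if they are equal or lie on a
common cycle of length at most $\rho$. Distances between edges are measured
between their midpoints. Given a base vertex $o$, put $\hgt(x)=d(o,x)$. The
edges of a path, counted with repetition, are its {\it steps}. A step has
{\it level} $r$ if its endpoints have heights $r$ and $r+1$. A step whose
endpoints have the same height has no level. The following proposition
takes the place of the resolution of quasigeodesic polygons in
\cite{BF,Ali}.

\begin{prop}\label{resolution}
Let $c$ be a circuit of length $\ell$ in $X_v$, and fix a base vertex. The
steps of $c$ that have a level can be divided into pairs so that:
\begin{enumerate}
\item paired steps have the same level;
\item the pairs do not cross, when drawn as chords of a disk bounded by $c$;
\item for each $R>0$, at most $AP^2\ell/(2R)$ pairs fail to be $R$-close.
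\end{enumerate}
\end{prop}

\begin{proof}
Take a diagram for $c$ with at most $A\ell$ cells. The heights around a
cell trace a closed path in the line. So the boundary edges of the cell
that have a level can be joined in pairs of equal level by disjoint arcs in
the cell. There are at most $AP\ell/2$ arcs in all. They fit together into
disjoint tracks, and the tracks that reach the boundary pair the steps of
$c$. (The two steps along an edge that lies on no cell are paired with each
other.) This gives (1) and (2).

A track made of $j\ge1$ arcs runs through $j$ cells, consecutive ones
sharing an edge. Their boundaries map onto a 2-connected graph with at most
$Pj$ edges. Any two edges of such a graph lie on a cycle in it, so the ends
of the track are $Pj$-close. A pair that is not $R$-close therefore uses
more than $R/P$ arcs, and (3) follows.
\end{proof}

We call such a pairing a {\it resolution} of $c$.

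Let $v_0,e_1,v_1,\dots,e_k,v_k$ be a segment of $T$, $k\ge1$. A {\it
hallway} of length $k$ over it is a choice of points $x_i,y_i\in X_{e_i}$,
each a vertex or the midpoint of an edge. Its {\it widths} are the numbers
$d_{e_i}(x_i,y_i)$, and its {\it end widths} are $d_{v_0}(x_1,y_1)$ and
$d_{v_k}(x_k,y_k)$. It is {\it $\rho$-thin} if $d_{v_i}(x_i,x_{i+1})\le\rho$
and $d_{v_i}(y_i,y_{i+1})\le\rho$ for $0<i<k$.

\medskip
{\it Properly embedded condition.} There is a function $\eta$ such that,
for every edge $e$ with an endpoint $v$, points of $X_e$ at distance at
most $r$ in $X_v$ are at distance at most $\eta(r)$ in $X_e$.

\medskip
{\it Flaring condition.} There are $K\ge 1$ and constants $C(\rho,k)$ such
that every $\rho$-thin hallway of length $k$ satisfies
\begin{equation}\label{flare}
\sum_{i=1}^k d_{e_i}(x_i,y_i)\le
K\bigl(d_{v_0}(x_1,y_1)+d_{v_k}(x_k,y_k)\bigr)+C(\rho,k).
\end{equation}
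Note that the end widths are measured in vertex spaces, and that $K$
depends on neither $\rho$ nor $k$.

\begin{thm}\label{combination}
For a tree of hyperbolic spaces $X$ that satisfies the properly embedded
condition, the following are equivalent:
\begin{enumerate}
\item[(a)] the 1-skeleton of $X$ is hyperbolic;
\item[(b)] $X$ is negatively curved;
\item[(c)] $X$ satisfies the flaring condition.
\end{enumerate}
\end{thm}

\begin{remark}
In the setting of \cite{Ali}, every edge has an endpoint at which all the
adjacent edge spaces are qi-embedded and have compact coarse intersections.
If an interior vertex of a $\rho$-thin hallway is of this kind, then one
width is bounded in terms of $\rho$. By properness all widths are then
bounded in terms of $\rho$ and $k$. Otherwise each $X_{e_i}$ is qi-embedded
in $X_{v_0}$ or in $X_{v_k}$, and $k\le2$. In both cases \eqref{flare}
holds.

The flaring condition of \cite{BF}, iterated, gives an $m$ such that the
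widths $w_i$ of a $\rho$-thin hallway satisfy
$w_i\le (w_{i-m}+w_{i+m})/4+H(\rho)$ for $m<i\le k-m$. Sum over $i$, and use
the qi-embedded condition to bound the first and last $m$ widths by the end
widths. This gives \eqref{flare}.
\end{remark}

For use in Section \ref{3} we work with weaker versions of the two
conditions. The {\it weak properly embedded condition} asks only that edges
of $X_e$ which are $r$-close in $X_v$ be at distance at most $\eta(r)$ in
$X_e$. A hallway is {\it $\rho$-tight} if its points are midpoints of edges
and, for $0<i<k$, the edges $x_i,x_{i+1}$ are $\rho$-close in $X_{v_i}$, as
are $y_i,y_{i+1}$. The {\it weak flaring condition} asks for \eqref{flare}
only for $\rho$-tight hallways.

Let $\gamma$ be a circuit in $X$, drawn as the boundary of a disk. Its
projection to $T$ is null-homotopic. So its horizontal steps can be joined
in pairs by disjoint chords, each chord joining two steps that cross the
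same edge $e$ of $T$ in opposite directions. Map each chord to a geodesic
in the corresponding $X_e$. The chords of positive length are the {\it
walls}. All the chords together cut the disk into {\it polygons}, and the
boundary of each polygon is a circuit in some $X_v$. The disk is {\it good}
if the total length $W$ of the walls is as small as possible. Let $b$ be
the number of walls and $n$ the number of steps of $\gamma$ that are not
horizontal. The perimeters of the polygons add up to $2W+n$, so
\begin{equation}\label{area}
\text{Area}(\gamma)\le W+A(2W+n).
\end{equation}

\begin{prop}\label{walls}
Suppose that $X$ satisfies the weak properly embedded and weak flaring
conditions. There is a constant $K_0$ such that every good disk satisfies
$W\le K_0(n+b)$.
\end{prop}

\begin{proof}
Put
\[\eps=\frac1{10K+4},\qquad m=\lceil2/\eps\rceil,\qquad
R=\lceil AP^2/\eps\rceil,\]
and let $\eta\ge\eta(R)$ be an integer. Choose $c_0\ge1$ so that
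$4\eta+2+2\delta\lceil\log_2t\rceil\le\eps t+c_0$ for all $t\ge1$.

Resolve the boundary of every polygon. Each edge of a wall gives two steps,
one in each adjacent polygon. A pair of $R$-close steps is {\it internal}
if both lie on the same wall. It is a {\it rung} if they lie on walls over
different edges of $T$. All other pairs are {\it exceptional}, and so are
the steps of walls that belong to them.

Two walls are {\it linked} if a step of one is paired with a step of the
other. In a polygon with $s$ walls the linked pairs form an outerplanar
graph, so there are at most $2s$ of them. Hence there are at most $4b$
linked pairs of walls in the disk.

\medskip
{\it Claim 1: There are at most $2\eps W+2n+8(2\eta+1)b$ exceptional steps.}

\smallskip
{\it Proof of Claim.} At most $\eps(2W+n)$ steps belong to pairs that are
not $R$-close, and at most $n$ are paired with steps of $\gamma$. It
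remains to show that two distinct walls $w,w'$ of a polygon, lying over the
same edge $e$, are joined by at most $2\eta+1$ pairs of $R$-close steps.

Orient the boundary of the polygon. Let $w$ run from $x$ to $y$ and $w'$
from $x'$ to $y'$. Let $(p,p')$ and $(q,q')$ be two such pairs, with $p$
before $q$ on $w$. Then $q'$ comes before $p'$ on $w'$, and
$d_e(p,p'),d_e(q,q')\le\eta$. Replace the two chords by chords inside the
polygon from $x$ to $y'$ and from $y$ to $x'$. The routes $x,p,p',y'$ and
$y,q,q',x'$ show that $W$ drops by at least $d_e(p,q)-2\eta$. The disk is
good, so $d_e(p,q)\le2\eta$. The claim follows, since $w$ is a geodesic in
$X_e$.

\medskip
{\it Claim 2: Let $x,y$ be edges of a wall $w$ of a polygon $Q$ in $X_v$.
Let $I$ be the part of $w$ strictly between them, and let $\exc(I)$ be the
number of its exceptional steps in $Q$. If no step of $I$ belongs to a rung
in $Q$, then}
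\[d_v(x,y)\le\exc(I)+\eps\,\ell(I)+c_0.\]

{\it Proof of Claim.} We may assume that $\ell(I)\ge1$. Let $x',y'$ be the
endpoints of $I$ and let $z$ be a vertex of $I$ of least height.
Consecutive vertices of $I$ have Gromov product at least $\hgt(z)-1/2$.
Iterating the hyperbolicity inequality gives
$(x'\cdot y')_o\ge\hgt(z)-1/2-\delta\lceil\log_2\ell(I)\rceil$. Hence
\[d_v(x,y)\le(\hgt(x')-\hgt(z))+(\hgt(y')-\hgt(z))+2
+2\delta\lceil\log_2\ell(I)\rceil.\]
Let $I'$ be the part of $I$ between $z$ and $x'$. For
$\hgt(z)\le r<\hgt(x')$ it has an odd number of steps of level $r$, so one
of them is paired with a step outside $I'$. That pair is exceptional or
internal. The steps of an internal pair are at most $\eta$ apart along $w$,
so in the internal case our step is among the first $\eta$ or the last
$\eta$ steps of $I'$. Thus $\hgt(x')-\hgt(z)\le\exc(I')+2\eta$. The same
holds for $y'$, and the claim follows from the choice of $c_0$.

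\medskip
Next we join the rungs into a foliation. Choose a root in the tree dual to
the chords. The polygons whose depth lies in a given residue class modulo
$m$ will be called {\it cut}. We choose the class so that the walls of the
cut polygons have total length, with multiplicity, at most
$2W/m\le\eps W$.

Let $w,w'$ be walls joined by rungs in a polygon that is not cut. Regard a
rung as joining the midpoints of its steps. Two consecutive rungs between
$w$ and $w'$ bound a {\it box}, whose sides are intervals $I\subset w$ and
$I'\subset w'$. The {\it size} of the box is $N=\max\{\ell(I),\ell(I')\}$.

We define a homeomorphism $I\to I'$ as follows. Let $Z\subset X_v$ be the
union of the edges of $w$ and $w'$ that meet $I$ or $I'$, together with a
cycle of length at most $R$ through the two edges of each of the two rungs
(when these edges are distinct). Then $Z$ has at most $2N+2R+2$ edges.
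Recall that the blocks of $Z$ are its bridges and its maximal 2-connected
subgraphs. The paths $I$ and $I'$ are embedded in $Z$, start in the same
block, and end in the same block. So they pass through the same sequence of
blocks, visiting each once. Map the part of $I$ in each block linearly onto
the part of $I'$ in that block. This homeomorphism has the following
property:
\begin{itemize}
\item[$(*)$] if neither a point nor its image is a vertex, then they lie in
$(2N+2R+2)$-close edges.
\end{itemize}

The rungs and boxes between $w$ and $w'$ form a {\it band}: a homeomorphism
between closed intervals of $w$ and $w'$, which may be single points. There
are at most $4b$ bands. Since pairs do not cross, the bands of a polygon
have disjoint intervals. So a point of a wall lies in at most one band on
each side. Following bands as far as possible in both directions divides
the points of the walls into {\it leaves}. A leaf follows a geodesic of the
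dual tree that does not pass through a cut polygon. It therefore has at
most $2m$ points. By the definition of a rung, it lies over a segment of
$T$.

We now choose a scale. Put $N_0=1$ and define inductively
\[\rho_j=2N_j+2R+2,\qquad C_j=\max_{k\le2m}C(\rho_j,k),\]
\[D_j=2m+C_j+2Kc_0,\qquad N_{j+1}=N_j+\lceil8mD_j/\eps\rceil,\]
where we take all $C(\rho,k)\ge0$. These numbers do not depend on $\gamma$.
Let $E_j$ be the set of points of walls whose leaf passes through the
interior of a box with size in $(N_j,N_{j+1}]$. It is a finite union of
intervals, and each point lies in fewer than $2m$ of the sets $E_j$. So for
some $j<\lceil2m/\eps\rceil$ the set $E=E_j$ has length at most $\eps W$.
Fix this $j$.

Delete the interiors of all boxes of size greater than $N_{j+1}$. There are
at most $2W/N_{j+1}$ such boxes, so at most $4b+2W/N_{j+1}$ bands remain.
They still contain every rung of every polygon that is not cut. From now on
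bands and leaves are those that remain. The set $E$ is still a union of
leaves.

Mark all points on the leaves through the endpoints of bands. There are at
most $4m$ marked points for each band. They divide the interiors of the
walls into at most
\[M=b+4m(4b+2W/N_{j+1})\]
open intervals. On each side, such an interval either misses the bands or
is carried by a band onto another such interval. Hence the intervals fall
into at most $M$ {\it strips}. A strip is a maximal sequence
$U_1,\dots,U_k$ of intervals, each carried onto the next by a band. It has
$k\le2m$ and lies over a segment $v_0,e_1,\dots,e_k,v_k$ of $T$.

\medskip
{\it Claim 3: With $|\cdot|$ denoting length, and summing over all
intervals $U$,}
\[\sum_U|U\setminus E|\le5K\eps W+K\bigl(2n+8(2\eta+1)b\bigr)+D_jM.\]

{\it Proof of Claim.} Consider the leaves of a strip that avoid $E$ and the
vertices. Only finitely many leaves meet a vertex, so if there are no such
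leaves the strip contributes nothing. Otherwise each of them determines a
sequence of edges, one on each wall of the strip. The leaves are linearly
ordered and each edge depends monotonically on the leaf. So there is a
first sequence $(x_i)$ and a last sequence $(y_i)$.

These leaves pass only through rungs and through boxes of size at most
$N_j$. By $(*)$, the edges $x_i,y_i$ form a $\rho_j$-tight hallway. Up to
finitely many points, $U_i\setminus E$ lies in the part of the wall from
$x_i$ to $y_i$ inclusive, which has length $d_{e_i}(x_i,y_i)+1$. Therefore
\begin{equation}\label{strip}
\sum_{i=1}^k|U_i\setminus E|\le2m+C_j+
K\bigl(d_{v_0}(x_1,y_1)+d_{v_k}(x_k,y_k)\bigr).
\end{equation}

Let $I\subset U_1$ be the path strictly between $x_1$ and $y_1$, and let
$Q$ be the polygon on the $v_0$ side of $U_1$. If $Q$ is cut, we use
$d_{v_0}(x_1,y_1)\le\ell(I)+c_0$. If $Q$ is not cut, then $U_1$ meets no
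band of $Q$, hence no rung of $Q$, and Claim 2 applies. The other end is
treated in the same way. Different ends use disjoint sets of steps. So the
sum of all the end widths is at most
\[\eps W+2\eps W+2c_0M+(\text{number of exceptional steps}).\]
Adding up \eqref{strip} and using Claim 1 proves the claim.

\medskip
The left side of Claim 3 is at least $(1-\eps)W$. The choice of $N_{j+1}$
gives $D_jM\le(1+16m)D_jb+\eps W$. Hence
\[W\le(5K+2)\eps W+K\bigl(2n+8(2\eta+1)b\bigr)+(1+16m)D_jb.\]
Since $(5K+2)\eps=1/2$ and $j<\lceil2m/\eps\rceil$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{combination}]
(c)$\Rightarrow$(b). We have $n+b\le\ell(\gamma)$. By Proposition
\ref{walls} and \eqref{area}, the area of $\gamma$ is bounded linearly in
$\ell(\gamma)$.

(b)$\Rightarrow$(c). Take a $\rho$-thin hallway. Moving its points by at
most $1/2$, we may assume that they are vertices. Let $\gamma$ be the
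circuit that crosses $X_{e_1},\dots,X_{e_k}$ at $x_1,\dots,x_k$ and returns
through $y_k,\dots,y_1$, using geodesics in the vertex spaces. Its length
is at most the sum of the end widths plus $2k(\rho+2)$. Let $z$ be a
2-chain modulo 2 with boundary $\gamma$. The squares of $z$ over $e_i$ form
a 1-chain in $X_{e_i}$ with boundary $x_i+y_i$, so there are at least
$d_{e_i}(x_i,y_i)$ of them. Thus
\begin{equation}\label{lower}
\sum_id_{e_i}(x_i,y_i)\le\text{number of cells of }z.
\end{equation}
Taking $z$ from a diagram for $\gamma$ gives \eqref{flare}, with $K$ the
isoperimetric constant of $X$.

(b)$\Rightarrow$(a) was recalled above. For (a)$\Rightarrow$(b) it is
enough to show that circuits of length at most $\ell$ have area bounded in
terms of $\ell$. If such a circuit has a horizontal step, it has a subpath
that crosses some $X_e$, runs in a vertex space, and crosses back. Replace
this subpath by a path of length at most $\eta(\ell)$ in $X_e$. This costs
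area at most $A(\ell+\eta(\ell))+\eta(\ell)$ and removes two horizontal
steps. Now use induction on the number of horizontal steps.
\end{proof}

The flaring condition involves only segments of $T$, and all the constants
above are uniform. So we obtain:

\begin{cor}
Under the properly embedded condition, $X$ is negatively curved if and only
if its parts over the segments of $T$ are uniformly negatively curved. If
$T$ is a single edge $[u,v]$, then $X$ is negatively curved if and only if
the diagonal map $X_e\to X_u\times X_v$ is a qi-embedding.
\end{cor}

\begin{remark}
Without properness, (c) does not imply (b). Let $T$ be an edge $[u,v]$. Let
$X_e\subset\mathbb Z^2$ be the comb formed by the nonnegative $x$-axis and
the segments $\{2^i\}\times[0,2^i]$, $i\ge0$. Form $X_u$ by joining all
vertices with the same first coordinate, and $X_v$ by joining all vertices
with the same second coordinate. Both are quasiisometric to a ray, and
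$d_e\le3(d_u+d_v)$ on vertices, so (c) holds. The corners of the square
$[2^i,2^{i+1}]\times[0,2^i]$ give a circuit of length 8 in $X$. Counting
squares as for \eqref{lower} shows that its area is at least $2^i$.
\end{remark}

\section{Application to graphs of groups}\label{3}

We use Bowditch's form of relative hyperbolicity \cite{Bow}. For f.g.\
groups it agrees with Gromov's; see \cite{Hru}. A graph is {\it fine} if
each edge lies on finitely many cycles of each length.

Let $\g_1,\dots,\g_r$ be infinite subgroups of an f.g.\ group $\g$. The
elements of $\Pi=\bigsqcup\g/\g_i$ are the {\it parabolic points}. A {\it
coned-off graph} is a connected $\g$-graph with finitely many orbits of
edges, whose vertex set consists of $\Pi$ and a finite nonzero number of
free orbits, and in which no two points of $\Pi$ are adjacent. We need two
standard facts \cite{Bow,Hru,Osi2,Tuk}.
\begin{itemize}
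\item[(F1)] $\g$ is hyperbolic relative to $\g_1,\dots,\g_r$ if and only if
some, equivalently every, coned-off graph is fine and hyperbolic. For $r=0$
this says that $\g$ is hyperbolic.
\item[(F2)] In that case an infinite subgroup of $\g$ either fixes a unique
parabolic point or contains an element that is loxodromic on the coned-off
graph. A subgroup of the second kind is virtually cyclic, or contains three
loxodromic elements with pairwise disjoint sets of fixed points at
infinity.
\end{itemize}

Let $G$ act on a tree $T$, without inversions and with finite quotient.
Assume that the vertex groups $G_v$ and the edge groups $G_e$ are f.g.
Assume that each $G_v$ is relatively hyperbolic, with set of parabolic
points $\Pi_v$, these structures being chosen equivariantly. For an edge
$e=[u,v]$, we say that $p\in\Pi_u$ and $q\in\Pi_v$ are {\it matched} if
their stabilizers in $G_u$ and $G_v$ have infinite intersection.

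\begin{definition}
This splitting of $G$ is a {\it graph of relatively hyperbolic groups} if,
across each edge $e$, every parabolic point is matched with at most one
point, and the matched pairs fall into finitely many $G_e$-orbits. A {\it
parabolic tree} is a component of the graph whose vertex set is
$\bigsqcup\Pi_v$ and whose edges are the matched pairs.
\end{definition}

The first requirement says that each parabolic tree projects injectively to
$T$; that is, distinct maximal parabolic subgroups of a vertex group are
not merged. An element of $G_e$ may be parabolic on one side and loxodromic
on the other, as happens for limit groups in \cite{Ali}.

Let $X_e$ be a Cayley graph of $G_e$ together with one cone vertex for each
matched pair, joined to an orbit of its stabilizer. Let $X_v$ be a
coned-off graph for $G_v$ with vertex set $G_v\sqcup\Pi_v$. After adding
finitely many orbits of edges to each $X_v$, the graphs $X_e$ embed
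equivariantly in the adjacent $X_v$. By (F1) we get a tree of hyperbolic
spaces $X$, with fine vertex spaces, on which $G$ acts cocompactly. The
parabolic trees are subgraphs of $X$ made of horizontal edges.

An edge of $X_v$ has finite stabilizer. It therefore lies in finitely many
edge spaces, and by fineness it is $r$-close to finitely many edges. So
there are finitely many $G$-orbits of triples $(e,x,y)$ in which $x,y$ are
edges of $X_e$ that are $r$-close in an adjacent vertex space. Hence the
weak properly embedded condition holds.

For a vertex or edge $\sigma$ of $T$, fix a vertex $o_\sigma\in X_\sigma$.
For $g\in G_\sigma$ put
\[|g|_\sigma=d_\sigma(o_\sigma,go_\sigma),\qquad
\|g\|_\sigma=\lim_{N\to\infty}|g^N|_\sigma/N.\]
If parabolic trees $S,S'$ both lie over $\sigma$, let $d_\sigma(S,S')$ be
the distance between their cone vertices in $X_\sigma$.

\medskip
{\it Annuli flare condition.} There is a $K$ such that, whenever $g\in G$
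fixes a segment $[u,v]$ of $T$,
\[\sum_{e\subset[u,v]}\|g\|_e\le K(\|g\|_u+\|g\|_v).\]

{\it Parabolic flare condition.} There is a $K$ such that, whenever two
distinct parabolic trees $S,S'$ both lie over a segment $[u,v]$,
\[\sum_{e\subset[u,v]}d_e(S,S')\le K\bigl(d_u(S,S')+d_v(S,S')\bigr).\]
The second condition is modelled on the flaring of cone-bounded hallways in
\cite{MR}.

\begin{thm}\label{rh}
Let $G$ split as a graph of relatively hyperbolic groups. Then $G$ is
hyperbolic relative to the stabilizers of representatives of the orbits of
parabolic trees if and only if the annuli flare and parabolic flare
conditions hold.
\end{thm}

To pass from annuli to hallways we must turn a long element into one with
large translation length. For hyperbolic groups this is usually done by
multiplying by an element of a fixed finite set, as in \cite{AMS} for
linear groups. Here $X_e$ is not known to be hyperbolic, and we multiply by
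long powers instead.

\begin{lem}\label{closing}
Let $v$ be an endpoint of $e$, and let $H\le G_e$ contain an element that
is loxodromic on $X_v$. There is a finite set $F\subset H$ with the
following property. For every $\eps>0$ and every $h\in H$ with $|h|_e$
sufficiently large, there are $f_1,f_2\in F$ and $0\le s\le\eps|h|_e$ such
that $\|f_1^shf_2^s\|_e\ge|h|_e/4$.
\end{lem}

\begin{proof}
Write $o=o_e$ and $|h|=|h|_e$. Suppose first that $H$ contains
$\langle f\rangle$ with finite index, where $f$ is loxodromic. Then
$\|f\|_e\ge\|f\|_v>0$, so $|f^i|\le2\|f^i\|_e$ for large $|i|$. Let $F$
consist of $1$ and the inverses of a set of right coset representatives.
Take $s=1$, $f_1=1$, and $f_2$ such that $hf_2\in\langle f\rangle$.

Otherwise let $F$ consist of three loxodromic elements as in (F2). Put
$L=\max_F|f|$ and $\tau=\min_F\|f\|_v>0$. We may assume that
$\eps L\le1/16$. Put $s=\lfloor\eps|h|\rfloor$. Heights and Gromov products
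are taken in $X_v$, based at $o$. There is a $c$ such that
$(f^io\cdot f'^jo)\le c$ for distinct $f,f'\in F$ and all integers $i,j$.
So for any point $z$, at most one $f\in F$ has $(z\cdot f^io)>c+\delta$ for
some $i$. We can therefore choose $f_2$, and then $f_1\ne f_2$, so that
\[(h^{-1}o\cdot f_2^so)\le c+\delta,\qquad
(f_1^{-s}o\cdot hf_2^so)\le c+\delta.\]
Put $g=f_1^shf_2^s$. The first inequality gives
$d_v(o,hf_2^so)\ge s\tau-2(c+\delta)$ and
$(f_2^{-s}h^{-1}o\cdot f_2^{-s}o)\ge s\tau-c-\delta$. Since
$(f_2^{-s}o\cdot f_1^so)\le c$, it follows for large $s$ that
$(f_2^{-s}h^{-1}o\cdot f_1^so)\le c+\delta$.

Thus in the sequence $o,\,f_1^so,\,go,\,gf_1^so,\,g^2o,\dots$ consecutive
points are at least $s\tau-2(c+\delta)$ apart, and the Gromov product of
the two neighbours of each point, based at that point, is at most
$c+\delta$. Let $\alpha$ be the path in $X_e$ from $o$ to $f_1^so$ made of
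$s$ translates of a geodesic from $o$ to $f_1o$. Let $\beta$ be a geodesic
in $X_v$ from $f_1^so$ to $go$. By the local-to-global principle, for large
$s$ the path
\[q=\alpha\beta\cdot g(\alpha\beta)\cdots g^{N-1}(\alpha\beta)\]
is a quasigeodesic in $X_v$, with constants independent of $h$, $s$ and
$N$. By the Morse lemma there is an integer $c_1$, also independent of
them, such that $\hgt(y)-\hgt(x)\ge d_v(x,y)-c_1$ whenever $x$ precedes $y$
on $q$.

Let $p$ be a geodesic in $X_e$ from $o$ to $g^No$. The circuit formed by
$p$ and $q$ has length at most $4N|h|$. Resolve it by Proposition
\ref{resolution}. For $0\le j<N$ consider the levels $r$ with
\[\hgt(g^jo)+c_1\le r<\hgt(g^jf_1^so)-c_1.\]
There are at least $s\tau-3c_1\ge s\tau/2$ of them. Each is the level of an
odd number of steps of $g^j\alpha$ and of no other step of $q$. So at least
$s\tau/2$ steps of $g^j\alpha$ are paired with steps of $p$.

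Put $R=32AP^2/(\eps\tau)$, and call $j$ {\it bad} if none of these pairs is
$R$-close. Since $s\ge\eps|h|/2$, Proposition \ref{resolution}(3) shows
that at most $N/4$ indices are bad. For every other $j$ we get a point
$p_j$ of $p$ with $d_e(p_j,g^jo)\le\eta(R)+sL$. Pairs do not cross, so the
points $p_j$ occur in order along $p$. For at least $N/2-1$ indices $j$,
neither $j$ nor $j+1$ is bad. For these,
\[d_e(p_j,p_{j+1})\ge|g|-2\eta(R)-2sL\ge|h|-4sL-2\eta(R)\ge|h|/2\]
once $|h|$ is large. Hence $|g^N|\ge(N/2-1)|h|/2$. Divide by $N$ and let
$N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rh}]
Let $Y$ be obtained from $X$ by collapsing each parabolic tree to a point.
It is simply connected, and its 2-cells are those of $X$, with some squares
turned into triangles. Each edge of $Y$ lies on finitely many 2-cells. The
1-skeleton of $Y$ is a coned-off graph for $G$ and the stated subgroups.

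\medskip
{\it Claim 1: $G$ is hyperbolic relative to these subgroups if and only if
$Y$ is negatively curved.}

\smallskip
{\it Proof of Claim.} If the 1-skeleton is fine and hyperbolic, it has
finitely many orbits of cycles of each length. So cycles of bounded length
have bounded area, and $Y$ is negatively curved. Conversely, let $Y$ be
negatively curved. Then its 1-skeleton is hyperbolic. A smallest 2-chain
modulo 2 bounded by a cycle of length $\ell$ has $O(\ell)$ cells, and they
are connected to one another through shared edges. There are only finitely
many such chains containing a given edge, so the 1-skeleton is fine. Now
apply (F1).

\medskip
Suppose that $Y$ is negatively curved. Let $\gamma$ be the circuit around a
hallway of $X$. A diagram for its image in $Y$ gives a 2-chain $z$ modulo 2
in $X$. The 1-cycle $\partial z+\gamma$ lies in the union of the parabolic
trees, which is a forest, so it vanishes. By \eqref{lower}, the sum of the
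widths is at most a fixed multiple of the length of the image of $\gamma$.

If $g$ fixes $[u,v]$, apply this to the hallway $x_i=o_{e_i}$,
$y_i=g^No_{e_i}$. It is $\rho$-thin for a $\rho$ independent of $N$.
Dividing by $N$ and passing to the limit gives the annuli flare condition.
For the parabolic flare condition use the hallway whose sides run along $S$
and $S'$. The image of its circuit has length $d_u(S,S')+d_v(S,S')$.

Conversely, assume that both conditions hold, with a constant $K\ge1$.

\medskip
{\it Claim 2: $X$ satisfies the weak flaring condition.}

\smallskip
{\it Proof of Claim.} Let $J$ be the segment $u=v_0,e_1,\dots,e_k,v_k=v$,
and let $H$ be its pointwise stabilizer. For $g\in H$ put
$\Sigma_t=\sum_{t<i\le k-t}\|g\|_{e_i}$. Translation length in a vertex
space is at most that in an adjacent edge space. So for $0<t<k/2$ the
annuli flare condition for $[v_t,v_{k-t}]$ gives
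$\Sigma_t\le K(\Sigma_{t-1}-\Sigma_t)$. With $\theta=K/(K+1)$ and
$t(i)=\min\{i-1,k-i\}$, it follows that
\begin{equation}\label{decay}
\|g\|_{e_i}\le K\theta^{t(i)}(\|g\|_u+\|g\|_v).
\end{equation}

We show that there is a constant $C_J$ such that, for all $h\in H$ and all
$i$,
\begin{equation}\label{word}
|h|_{e_i}\le8K\theta^{t(i)}(|h|_u+|h|_v)+C_J.
\end{equation}
This is clear if $H$ is finite. If $H$ is infinite and fixes a parabolic
point at each end of $e_i$, then these points are matched. So $H$ fixes a
vertex of $X_{e_i}$, and $|h|_{e_i}$ is bounded. In the remaining case (F2)
allows us to apply Lemma \ref{closing} at one end of $e_i$. Put
$\mu=\max_F(|f|_u+|f|_v)$ and choose $\eps>0$ with $16K\mu\eps\le1$. If
$|h|_{e_i}$ is large, then \eqref{decay} for $g=f_1^shf_2^s$ gives
\[|h|_{e_i}\le4K\theta^{t(i)}\bigl(|h|_u+|h|_v+2\mu\eps|h|_{e_i}\bigr)
\le4K\theta^{t(i)}(|h|_u+|h|_v)+\tfrac12|h|_{e_i}.\]
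This proves \eqref{word}. Summing over $i$, we get
\begin{equation}\label{sum}
\sum_i|h|_{e_i}\le16K(K+1)(|h|_u+|h|_v)+kC_J.
\end{equation}

Now fix $\rho$ and $k$. A {\it side} is an oriented segment of length $k$
together with edges $x_i\subset X_{e_i}$, consecutive ones being
$\rho$-close. Each edge is $\rho$-close to finitely many edges, and each of
these lies in finitely many edge spaces. So there are finitely many
$G$-orbits of sides. Choose representatives so that two of them lie over
the same oriented segment whenever their segments are in the same orbit.
After a translation, a $\rho$-tight hallway has sides $(x_i)$ and
$(hx_i')$, where $(x_i)$ and $(x_i')$ are representatives over the same
segment $J$ and $h$ fixes $J$. Its widths and end widths differ from
$|h|_{e_i}$, $|h|_u$ and $|h|_v$ by amounts bounded in terms of $\rho$ and
$k$. Only finitely many $J$ occur, so \eqref{sum} gives \eqref{flare} with
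the constant $16K(K+1)$. The claim is proved.

\medskip
Thus Proposition \ref{walls} applies to $X$. A circuit of length $\ell$ in
$Y$ lifts to a circuit $\gamma$ in $X$ that consists of $\ell$ steps
outside the parabolic trees and at most $\ell$ {\it runs}, which are
geodesic arcs in parabolic trees. Take a good disk for $\gamma$. We have
$n\le\ell$, and it remains to bound $b$.

At most $W/(2K_0)$ walls are longer than $2K_0$, and at most $\ell$ walls
have an end outside the runs. A chord with both ends in the same parabolic
tree has length zero. So every other wall joins two runs in distinct
parabolic trees. By planarity at most $2\ell$ pairs of runs are joined in
this way.

Fix such a pair, lying in $S$ and $S'$, and suppose that it is joined by
$t\ge1$ walls of length at most $2K_0$. These walls lie over distinct edges
of $T$. Let $[u,v]$ be the smallest segment containing those edges. Both
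runs lie over $[u,v]$, and $d_u(S,S'),d_v(S,S')\le2K_0$. The parabolic
flare condition gives $t\le4KK_0$. Altogether
\[b\le\frac W{2K_0}+\ell+8KK_0\ell.\]
Proposition \ref{walls} now gives $W\le W/2+K_0(2+8KK_0)\ell$. By
\eqref{area} the area of $\gamma$, and hence of its image in $Y$, is
$O(\ell)$. So $Y$ is negatively curved, and Claim 1 completes the proof.
\end{proof}

When there are no parabolic points, the spaces $X_v$ and $X_e$ are Cayley
graphs, and we get the result stated in the introduction.

\begin{cor}\label{hyp}
The fundamental group of a finite graph of hyperbolic groups with f.g.\
edge groups is hyperbolic if and only if the annuli flare condition holds.
\end{cor}

For instance, let $G=G_1*_HG_2$, with $G_1,G_2$ hyperbolic and $H$ f.g.\
and almost malnormal in $G_1$. A segment with infinite stabilizer is an
edge, or a pair of edges meeting at a vertex of type $G_2$. So $G$ is
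hyperbolic if and only if there is a $K$ such that
\[\|h\|_H\le K(\|h\|_{G_1}+\|h\|_{G_2})\quad\text{and}\quad
\|h\|_H\le K(\|h\|_{G_1}+\|ghg^{-1}\|_{G_1})\]
for all $h\in H$ and all $g\in G_2\setminus H$ with $ghg^{-1}\in H$. Both
inequalities hold if $H$ is quasiconvex in $G_1$, which is the situation of
\cite{Ali}. Likewise, both conditions of Theorem \ref{rh} hold trivially
when every edge group is infinite and parabolic on both sides. This
recovers the combination theorem of \cite{BW} for such splittings of f.g.\
groups.

We do not decide whether the condition in Corollary \ref{hyp} can be
replaced by the absence of Baumslag--Solitar subgroups. The double of a
torsion-free hyperbolic group along an f.g.\ malnormal subgroup has no such
subgroups, and by \eqref{flare} it can be hyperbolic only if the subgroup
is quasiconvex. A positive answer would therefore settle the malnormal case
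of Swarup's quasiconvexity question for torsion-free groups; compare
\cite{Mit}.

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, {\it Semigroups
containing proximal linear maps}, Israel J. Math. 91 (1995).

\bibitem{Ali} E. Alibegovi\'c, {\it A combination theorem for relatively
hyperbolic groups}, Bull. London Math. Soc. 37 (2005).

\bibitem{BF} M. Bestvina and M. Feighn, {\it A combination theorem for
negatively curved groups}, J. Differential Geom. 35 (1992); addendum and
correction, 43 (1996).

\bibitem{BW} H. Bigdely and D. Wise, {\it Quasiconvexity and relatively
hyperbolic groups that split}, Michigan Math. J. 62 (2013).

\bibitem{Bow} B. Bowditch, {\it Relatively hyperbolic groups}, Internat. J.
Algebra Comput. 22 (2012).

\bibitem{BH} M. Bridson and A. Haefliger, {\it Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem{Dah} F. Dahmani, {\it Combination of convergence groups}, Geom.
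Topol. 7 (2003).

\bibitem{Gau} F. Gautero, {\it Geodesics in trees of hyperbolic and
relatively hyperbolic groups}, arXiv:0710.4079.

\bibitem{GH} F. Gautero and M. Heusener, {\it Cohomological
characterization of relative hyperbolicity and combination theorem}, Publ.
Mat. 53 (2009).

\bibitem{Ger} S. Gersten, {\it Cohomological lower bounds for isoperimetric
functions on groups}, Topology 37 (1998).

\bibitem{Hal} R. Halder, {\it A combination theorem for trees of metric
bundles}, arXiv:2206.14692.

\bibitem{Hru} G. C. Hruska, {\it Relative hyperbolicity and relative
quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem{KS} M. Kapovich and P. Sardar, {\it Trees of hyperbolic spaces},
arXiv:2202.09526.

\bibitem{Mit} M. Mitra, {\it Height in splittings of hyperbolic groups},
arXiv:math/0403125.

\bibitem{MR} M. Mj and L. Reeves, {\it A combination theorem for strong
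relative hyperbolicity}, Geom. Topol. 12 (2008).

\bibitem{Mos} L. Mosher, {\it A hyperbolic-by-hyperbolic hyperbolic group},
Proc. Amer. Math. Soc. 125 (1997).

\bibitem{Osi} D. Osin, {\it Relative Dehn functions of amalgamated products
and HNN-extensions}, Contemp. Math. 394 (2006).

\bibitem{Osi2} D. Osin, {\it Relatively hyperbolic groups: intrinsic
geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math.
Soc. 179 (2006).

\bibitem{Tuk} P. Tukia, {\it Convergence groups and Gromov's metric
hyperbolic spaces}, New Zealand J. Math. 23 (1994).

\end{thebibliography}

\end{document}
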